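# The planar contact process with fast stirring: scaling limit and critical value

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the critical birth rate of the contact process on $\mathbb Z^2$ with stirring rate $N$ is $1+\frac{\log N}{2\pi N}+\frac{\theta_c+o(1)}{N}$. The leading constant is twice the one conjectured by Levit and Valesin. In the critical window the process converges to a measure-valued Markov process, a renormalized solution of the two-dimensional KPP equation with branching noise. The number $\theta_c$ is the critical point of this limit.

## 1. Results

In the contact process with stirring on $\mathbb Z^d$, a particle dies at rate $1$. At rate $\lambda$ it sends a child to a uniformly chosen neighbour, and the birth is suppressed if that site is occupied. The states at the ends of each edge are exchanged at rate $N$. Let $\lambda_c(N)$ be the critical value for survival.

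**Previous results.** Durrett and Neuhauser [DN] proved that $\lambda_c\to1$. Konno [Ko] showed that $\lambda_c-1$ has order $N^{-1/3}$, $N^{-1}\log N$ and $N^{-1}$ for $d=1$, $d=2$ and $d\ge3$ respectively. For $d\geq 3$ the constant was found by Katori [Ka] and Berezin–Mytnik [BM]; see also [MS]. For $d=2$, Levit and Valesin [LV] proved $\liminf N(\lambda_c-1)/\log N\ge 1/4\pi$ and expected this to be sharp.

For long-range contact processes, Mueller and Tribe [MT] obtained a stochastic KPP equation as the scaling limit in $d=1$. Durrett and Perkins [DP] obtained super-Brownian motion, with no interaction, in $d\ge2$. Singular competition between two *different* superprocesses was constructed by Evans and Perkins [EP]. Self-collisions of the free superprocess were renormalized by Rosen [R]. I know of no earlier construction of a planar superprocess with singular competition against itself.

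From now on $d=2$.

**Theorem 1.** *There is $\theta_c\in\mathbb R$ such that*
$$\lambda_c(N)=1+\frac{\log N}{2\pi N}+\frac{\theta_c+o(1)}{N}.$$

The factor $2$ has a simple origin. The bound in [LV] counts collisions between relatives that separated less than about one time unit ago. In fact, separation times up to order $N$ contribute.

We therefore rescale time, space and mass by $N$. Put
$$\ell_N=\frac{\log N}{2\pi},\qquad b=\ell_N+\theta,\qquad\lambda=1+b/N.$$
The process $X_t$ *at level $N$ with parameter $\theta$* lives on $N^{-1}\mathbb Z^2$. It has death rate $N$, birth rate $\lambda N$ and stirring rate $N^2$. Levels need not be integers. We identify a finite set $A$ of sites with the measure $N^{-1}\sum_{x\in A}\delta_x$. We write $|\mu|$ for total mass, so $|A|=\#A/N$.

Let $\gamma,t_0>0$ be small absolute constants, fixed in Section 4. Define
$$\|\mu\|=\int(1+|x|)\,d\mu+\sup_{x,\ \rho\le1}\rho^{\gamma-2}\mu(B(x,\rho)),\qquad \mathcal M=\{\mu\ge0:\|\mu\|<\infty\}.$$
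For a set at level $N$, the supremum is restricted to $\rho\ge N^{-1/4}$. We say that $A_N\to\mu$ *regularly* if $A_N\to\mu$ weakly and $\|A_N\|$ is bounded.

**Theorem 2.** *For each $\theta\in\mathbb R$ there is a Markov process $(\mathbf P^\mu)$ on $\mathcal M$, invariant under the isometries of the plane, with the following properties.*

*(a) If $A_N\to\mu$ regularly, the level-$N$ process started from $A_N$ converges to $\mathbf P^\mu$ in finite-dimensional distributions.*

*(b) For continuous compactly supported $f,g\ge0$, we have $\mathbf E^{f\,dx}e^{-X_t(g)}=\mathbf E^{g\,dx}e^{-X_t(f)}$.*

*(c) Let $P_\delta=e^{\delta\Delta}$ and $c_\delta=\frac1{4\pi}\log\frac1\delta-c_0$, where the constant $c_0$ is defined by (2.5). For $0\le g\in C_c^\infty$ and $t\le t_0$,*
$$\mathbf E^\mu e^{-X_t(g)}-e^{-\mu(g)}=\lim_{\delta\downarrow0}\int_0^t\mathbf E^\mu\Big[e^{-X_s(g)}\Big\{X_s\big(g^2-\Delta g-(\theta+c_\delta)g\big)+\int g\,(P_\delta X_s)^2dx\Big\}\Big]ds .$$

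*(d) Let $\pi_\theta(\mu)=\lim_{t\to\infty}\mathbf P^\mu(X_t\ne0)$. Then $\pi_\theta(\mu)>0$ for some $\mu$ if and only if $\theta>\theta_c$, with $\theta_c$ as in Theorem 1.*

Part (c) is the sense in which the limit solves
$$\partial_tu=\Delta u+(\theta+\infty)u-u^2+\sqrt{2u}\,\dot W\qquad\text{on }\mathbb R^2 .$$
This is the continuum equation of directed percolation, or Reggeon field theory [CS]. I do not claim that (c) alone characterizes the process, and $\theta_c$ is not explicit.

**Method.** Comparison with a branching process loses a factor $e^{bt}\approx N^{t/2\pi}$. We construct an approximate duality between two *different* levels whose error is $N^{-c}$. For small $t$ this beats the loss, so the laws form a Cauchy sequence. Approximate duality goes back to Mytnik [My], and a similar trade of a power against a logarithm appears in [DW].

To identify $\theta_c$ we adapt Swart's sharpness argument [S] and the Bezuidenhout–Grimmett construction [BG]. Both must be made uniform in $N$, and stirring destroys the FKG inequality.

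## 2. Preliminaries

Constants $C,c$ may change from line to line and never depend on $N$. The level $N$ is always large in terms of the parameters already fixed.

**Graphical representation.** Put stirring marks on edges at rate $N^2$, death marks on sites at rate $N$, and arrows on directed edges at rate $\lambda N/4$. A *path* follows all stirring marks it meets, may follow arrows, and avoids death marks. Let $X^A_t$ be the set reached at time $t$ from $A$.

This set is additive in $A$ and increasing in $\theta$. Time reversal gives self-duality: $P(X_t^A\cap A'=\emptyset)=P(X^{A'}_t\cap A=\emptyset)$. The function $m_N(t)=E\,\#X^0_t$ is submultiplicative.

Let $\Delta_N\varphi(x)=N^2\sum_{y\sim x}(\varphi(y)-\varphi(x))$ and $D=1+\lambda/4N$. For a set $\mathcal A$ of trajectories of duration $t$,
$$E\,\#\{\text{paths from $x$ with trajectory in }\mathcal A\}=e^{bt}P_x(\text{the walk with generator $D\Delta_N$ is in }\mathcal A).\tag{2.1}$$

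Only marks at occupied sites matter. If the birth and death rates per particle are changed by at most $\alpha$, the new law $P'$ of these marks up to time $t$ satisfies
$$\mathrm{Ent}(P'|P)\le C\alpha^2E'\!\int_0^t|X_s|\,ds,\qquad P'(\mathcal E)\log\frac1{P(\mathcal E)}\le \mathrm{Ent}(P'|P)+1.\tag{2.2}$$
Indeed, each of the $N|X_s|$ particles contributes entropy at rate $O(\alpha^2/N)$.

**Heat kernels.** Write $dz$ for $N^{-2}$ times counting measure. Let $q_s$ be the kernel of $e^{sD\Delta_N}$ with respect to $dz$, and $p_s$ the kernel of $P_s$. For $x\sim y$ put $\nabla q_s=q_s(x-\cdot)-q_s(y-\cdot)$. We use the following standard facts, for $s\le2$, $\rho\ge\sqrt s\vee N^{-1}$ and $N^{-1}\le\delta\le1$:
$$q_s(z)\le C(N^2\wedge s^{-1})e^{-|z|/\rho},\qquad |q_s-p_s|\le CN^{-1}s^{-2},\tag{2.3}$$
$$\|\nabla q_s\|_1\le \frac C{N\sqrt s},\qquad\int_r^\infty\|\nabla q_u\|_2^2\,du=\frac{q_{2r}(0)}{4DN^2},\tag{2.4}$$
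$$2\int_0^\delta q_{2u}(x-y)\,du=\ell_N-c_\delta+O(N^{-1/2}).\tag{2.5}$$
The identity in (2.4) follows by differentiating $\|q_u\|_2^2$. Formula (2.5) holds because the walk on $\mathbb Z^2$ with rate one per edge is at a given neighbour of its starting point with probability $(4\pi t)^{-1}+O(t^{-2})$.

**The generator $\mathcal L$.** Sums over pairs below are over ordered pairs of points of $X$. For symmetric $k$, set
$$Q(\varphi)=\tfrac14\sum_{x\sim y}\varphi(x),\qquad Q=Q(1)\le N|X|,\qquad X^{(2)}(k)=N^{-2}\sum_{x\ne y}k(x,y).$$
Also let $k^\circ(x)$ be the average of $k(x,\cdot)$ over the four neighbours of $x$, and $Xk(x)=\int k(x,y)X(dy)$. Then
$$\mathcal LX(\varphi)=X(D\Delta_N\varphi+b\varphi)-\lambda Q(\varphi),\tag{2.6}$$
$$\begin{aligned}\mathcal LX^{(2)}(k)={}&X^{(2)}\big(D(\Delta_N^x+\Delta_N^y)k+2bk\big)+2\lambda X(k^\circ)-2\lambda Q(Xk)\\&-\sum_{x\sim y}\big[k(x,x)+k(y,y)-2k(x,y)\big].\end{aligned}\tag{2.7}$$
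In (2.7), the second term counts parent–child pairs and the third removes suppressed births. The last removes jumps of one member of a pair onto the other.

**Lemma 3.** *Let $t\le1$ and $B=e^{b_+t}$. Let $\varphi\geq0$ be bounded, with $\varphi(x)\le e^{\sqrt N|x-y|}\varphi(y)$. Put $I=\int_0^t\|q_s\varphi\|_\infty ds+\|\varphi\|_\infty/N+X_0(q_t\varphi)$. Then for integers $p\ge1$,*
$$EX_t(\varphi)^p\le C_pB^pI^{p-1}X_0(q_t\varphi).$$

*Proof.* If $0\le\psi\le N$ has the same log-Lipschitz bound, Taylor expansion gives
$$e^{-X(\psi)}\mathcal Le^{X(\psi)}\le X(D\Delta_N\psi+b_+\psi+C_1\psi^2).$$
Take $a_0=c/(BI)$ and $\psi_s=a(s)q_{t-s}\varphi$, where
$$a(s)=a_0\exp\Big(b_+(t-s)+2C_1Ba_0\int_0^{t-s}\|q_r\varphi\|_\infty dr\Big)\le2Ba_0 .$$
Then $e^{X_s(\psi_s)}$ is a supermartingale. Hence $Ee^{a_0X_t(\varphi)}-1\le CBa_0X_0(q_t\varphi)$, which gives the claim. ∎

Let $R_\rho(\mu)=|\mu|+\sup_x\rho^{-2}\mu(B(x,\rho))$, so that $R_{\rho'}\le CR_\rho$ for $\rho'\ge\rho$. Let $w_\rho(x)=\rho^{-2}e^{-|x|/\rho}$. Apply Lemma 3 to $1$ and to the translates of $w_\rho$, and integrate over the translates. For $N^{-1/2}\le\rho\le1$ this gives
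$$ER_\rho(X_t)^p\le C_pN\big(B(R_\rho(X_0)+\log N)\big)^p.\tag{2.8}$$
Thus, if the bracket is at most $N^\beta$, the event $R_\rho(X_t)>N^{2\beta}$ contributes less than any power of $1/N$ to every moment. Finally, (2.6) with $\varphi=1$ gives
$$\lambda E\int_0^tQ_s\,ds\le B|X_0|.\tag{2.9}$$

## 3. Approximate duality between two levels

Let $X,Y$ be configurations at levels $N,N'\in[n,2n]$, with the same parameter $|\theta|\le\sqrt n$. Primes refer to $Y$. The two lattices may be rotated or shifted relative to each other.

Take $n^{-1/2}\le\varepsilon\le\delta\le\frac12$ and $\sigma=\delta+\varepsilon$. For $0\le s\le\delta$ define
$$\varphi_s=P_{\sigma-s}Y,\qquad \psi_s=P_{\sigma-s}X,\qquad Z=X(\varphi_0)=Y(\psi_0),$$
$$k(x,y)=\int_0^\delta\!\!\int q_s(x-z)q_s(y-z)\varphi_s(z)\,dz\,ds,\qquad U=X^{(2)}(k).$$
Define $U'$ by exchanging the roles of the two configurations. Finally put
$$H=e^{-Z}(1+U+U'),\qquad R=\log n+|\theta|+R_{n^{-1/4}}(X)+R_{n^{-1/4}}(Y).$$

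**Proposition 4.** *There are absolute constants $\nu,C>0$ such that, for $\delta=n^{-\nu}$ and $\varepsilon$ a suitable fixed power of $\delta$,*
$$|H-e^{-Z}|\le\delta R^C,\qquad|(\mathcal L-\mathcal L')H|\le\delta^{1/2}R^C(1+Q+Q').$$

*Proof.* Write $\simeq$ for equality up to an error
$$\big(\delta^{1/2}+\varepsilon^{1/2}\delta^{-C}+n^{-1/4}\varepsilon^{-C}\big)R^C(1+Q+Q').$$
At the end we take $\varepsilon=\delta^{2C+1}$ and then $\nu$ small, so that $\delta^{1/2}$ is the largest of the three terms. Note that $\varphi_s,\psi_s\le CR$, and that their derivatives of bounded order are at most $CR\varepsilon^{-C}$.

*Step 1: the exponential.* Births and deaths occur at total rate at most $Cn^2R$ and change $Z$ by at most $C(1\wedge R/n)$. Swaps that move a particle occur at rate at most $Cn^3R$ and change $Z$ by at most $C(1\wedge R\delta^{-1/2}n^{-2})$. Taylor expansion and (2.6) give
$$e^Z\mathcal Le^{-Z}\simeq-X(\Delta\varphi_0)-bZ+Q(\varphi_0)+X(\varphi_0^2).\tag{3.1}$$
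Since $X(\Delta\varphi_0)=Y(\Delta\psi_0)$,
$$e^Z(\mathcal L-\mathcal L')e^{-Z}\simeq(\ell_{N'}-\ell_N)Z+Q(\varphi_0)-Q'(\psi_0)+X(\varphi_0^2)-Y(\psi_0^2).\tag{3.2}$$
The right side is at most $R^C(1+Q+Q')$ in absolute value.

*Step 2: the size of $U$.* Let $W_s(z)=X^{(2)}(q_s(\cdot-z)\otimes q_s(\cdot-z))$, so that $0\le W_s\le(q_sX)^2$ and $W_0=0$. Then
$$U=\int_0^\delta\!\!\int W_s\varphi_s\,dz\,ds=Y(\chi),\qquad\chi(y)=\int_0^\delta\!\!\int p_{\sigma-s}(y-z)W_s(z)\,dz\,ds.$$
By (2.3), $\|q_sX\|_\infty\le C(N^2\wedge s^{-1})\delta R$ for $s\le2\delta$. Also $\int p_{\sigma-s}(y-z)\,q_sX(z)\,dz\le\|\psi_s\|_\infty$. Hence $U$, $\|Xk\|_\infty$ and $\|\chi\|_\infty$ are at most $\delta R^C$. This proves the first claim.

It also shows that any transition of either configuration changes $U$ by at most $\delta R^C/n$. The same holds for $U'$. By the rates in Step 1, the cross terms in the product rule are at most $\delta^{1/2}R^C$. Therefore
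$$e^Z(\mathcal L-\mathcal L')H\simeq e^Z(\mathcal L-\mathcal L')e^{-Z}+(\mathcal L-\mathcal L')(U+U').\tag{3.3}$$

*Step 3: the terms of (2.7).* By Step 2, $2bU\simeq0$ and $Q(Xk)\simeq0$. The Laplacian term equals
$$\int_0^\delta\!\!\int(\partial_sW_s)\varphi_s\,dz\,ds=\int W_\delta\varphi_\delta\,dz-\int_0^\delta\!\!\int W_s\,\partial_s\varphi_s\,dz\,ds.$$
By (2.3), $\int W_\delta\varphi_\delta\,dz\simeq\int(P_\delta X)^2\varphi_\delta\,dx$.

For $x\sim y$,
$$k(x,x)+k(y,y)-2k(x,y)=\int_0^\delta\!\!\int(\nabla q_s)^2\varphi_s\,dz\,ds.$$
By (2.3) and (2.4), the measure $(\nabla q_s)^2dz\,ds$ has mass $\frac14+O(1/N)$. All but $O(1/N)$ of it lies in $\{s\le1/N,\ |z-x|\le N^{-1/4}\}$. So the last sum in (2.7) is $\simeq Q(\varphi_0)$.

In $k^\circ(x)$, write $\varphi_s(z)=\varphi_0(x)+(\varphi_s(z)-\varphi_0(x))$. The first part is computed by (2.5). In the second part, times $s\le N^{-1/2}$ contribute $O(N^{-1/4}R\varepsilon^{-C})$. For larger $s$, (2.3) lets us replace $q_s$ by $p_s$, and sums by integrals, with the same error. Since $p_s^2=p_{s/2}/8\pi s$, we obtain
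$$2\lambda X(k^\circ)\simeq(\ell_N-c_\delta)X(\varphi_0)+X(J\varphi),\qquad J\varphi=\int_0^\delta\frac{P_{s/2}\varphi_s-\varphi_0}{4\pi s}\,ds .$$
Altogether,
$$\mathcal LU\simeq-\int_0^\delta\!\!\int W_s\partial_s\varphi_s\,dz\,ds+\int(P_\delta X)^2\varphi_\delta\,dx-Q(\varphi_0)+(\ell_N-c_\delta)X(\varphi_0)+X(J\varphi).\tag{3.4}$$

*Step 4: cancellation.* By (2.6) and Step 2, $\mathcal L'U\simeq Y(\Delta\chi)$. This is exactly the first term of (3.4). Since $\varphi_\delta=P_\varepsilon Y$, the second term of (3.4) is $Y(\psi_0^2)+O(\varepsilon^{1/2}\delta^{-C}R^C)$. Thus
$$(\mathcal L-\mathcal L')U\simeq Y(\psi_0^2)-Q(\varphi_0)+(\ell_N-c_\delta)Z+X(J\varphi).$$
By symmetry,
$$(\mathcal L-\mathcal L')U'\simeq-X(\varphi_0^2)+Q'(\psi_0)-(\ell_{N'}-c_\delta)Z-Y(J\psi).$$
Here $X(J\varphi)=Y(J\psi)$, because $P_{s/2}\varphi_s=P_{\sigma-s/2}Y$. The sum of these two lines cancels (3.2), and (3.3) completes the proof. ∎

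## 4. The scaling limit

Let $d(\mu,\mu')$ be the supremum of $|\mu(f)-\mu'(f)|$ over $1$-Lipschitz $f$ supported in a unit ball. A partition of unity gives $\|P_\sigma(\mu-\mu')\|_\infty\le C\sigma^{-3/2}d(\mu,\mu')$.

We discretize measures in two ways.

* The set $\mu^{[n]}$ has $\lfloor n\mu(S)\rfloor$ level-$n$ sites in each square $S$ of the grid of mesh $n^{-1/4}$. It satisfies $d(\mu,\mu^{[n]})\le Cn^{-1/4}(1+|\mu|)$, and $R_{n^{-1/4}}$ and $\|\cdot\|$ grow by at most a constant factor. In particular $\mu^{[N]}\to\mu$ regularly for $\mu\in\mathcal M$.
* The random set $\mathrm{Ber}(g)$ contains each site $x$ independently with probability $1-e^{-g(x)/N}$. It misses a given set $A$ with probability exactly $e^{-A(g)}$.

**Proposition 5.** *There are absolute $\kappa,c,C>0$ with the following property. Let $C\le M\le N$, $t\le\kappa$, and $|\theta|\vee e^{\theta t}\le M^\kappa$. Let $f,g\ge0$ have supremum and Lipschitz constant at most $M^\kappa$. Put $\Phi(\mu)=\mu(f)^je^{-\mu(g)}$ with $j\in\{0,1,2,3\}$. Subscripts on expectations denote levels.*

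*(a) Let $f,g$ be supported in $B(0,M^\kappa)$. Let $A,A'$ be sets at levels $N,M$ with $d(A,A')\le M^{-1/5}$. Assume $R_{n^{-1/4}}(A)\le n^\kappa$ for $M\le n\le N$, and $R_{M^{-1/4}}(A')\le M^\kappa$. Then*
$$|E_N\Phi(X^A_t)-E_M\Phi(X_t^{A'})|\le CM^{-c}.$$

*(b) $\big|N\,E_N[\Phi(X_t^0)-\Phi(0)]-M\,E_M[\Phi(X^0_t)-\Phi(0)]\big|\le CM^{-c}$.*

*Proof.* It suffices to compare two levels in $[n,2n]$ with error $Cn^{-c}$, and to sum over dyadic $n\geq M$. In (a) we use the sets $A^{[n]}$ at the intermediate levels.

(a) Run $X$ and $Y$ independently, with $Y_0=(g\,dx)^{[n]}$ and $R_{n^{-1/4}}(X_0)\le n^{4\kappa}$. Then
$$\frac d{ds}EH(X_s,Y_{t-s})=E(\mathcal L-\mathcal L')H(X_s,Y_{t-s}).$$
By (2.8), (2.9) and Proposition 4,
$$\int_0^tE|(\mathcal L-\mathcal L')H(X_s,Y_{t-s})|\,ds\le Cn^{-\nu/2+C\kappa}.\tag{4.1}$$
The same bound holds for $\|P_\sigma Y_0-g\|_\infty$. Therefore
$$Ee^{-X_t(g)}=Ee^{-Y_t(P_\sigma X_0)}+O(n^{-\nu/2+C\kappa}).$$
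The expectation on the right depends on $X_0$ only through $P_\sigma X_0$, and does not depend on its level. Since $\nu$ is small, this compares any two initial sets with $d\le n^{-1/6}$, and proves the case $j=0$.

For $j\ge1$ use $|x^j-((1-e^{-hx})/h)^j|\le Chx^{j+1}$ with $h=n^{-\nu/10}$, together with (2.8). Then take $\kappa$ small.

(b) We prove this with $\kappa$ replaced by a much smaller $\kappa'$, which we then rename $\kappa$. By (2.1) we may cut off $f,g$ outside $B(0,n^{\kappa'})$. Self-duality gives
$$u_N(x):=N\,E[1-e^{-X^x_t(g)}]=N\,P\big(x\in X_t^{\mathrm{Ber}(g)}\big).$$
By translation invariance and (2.1), $u_N$ has supremum and Lipschitz constant at most $Cn^{4\kappa'}$. Let $\phi$ be a smooth probability density at scale $n^{-\kappa/4}$ around $0$. Then
$$u_N(0)=EX_t^{\mathrm{Ber}(g)}(\phi)+O(n^{4\kappa'-\kappa/4}).$$
Apply Chernoff bounds in squares of side $n^{-1/4}$. Outside an event of superpolynomially small probability, $d(\mathrm{Ber}(g),g\,dx)\le n^{-1/5}$ and $R_{n^{-1/4}}(\mathrm{Ber}(g))\le n^{\kappa}$. So the comparison in (a) applies, and gives the case $j=0$.

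Finite differences give the other $j$, since $N\,EX_t^0(f)^{j+1}\le Cn^{C\kappa'}$ by Lemma 3. ∎

We use Proposition 5 repeatedly in the same way: to estimate a quantity uniformly in $N$, we move to a convenient level $M$ and use the crude bounds of Section 2 there.

Put $\Omega=20/(\kappa\wedge c)$. Fix $\gamma\le\kappa$ small enough for the proof of Theorem 2(c) below, and let $t_0=\gamma/4\Omega$. The hypotheses on $A$ and $A'=A^{[M]}$ in (a) then hold whenever $\|A\|\le M^{\kappa/2}$. When $M=N$, no comparison is needed.

**Lemma 6 (localization).** *Let $a,\omega\ge1$, $t\le t_0$ and $|\theta|t\le a$. Then $m_N(t)\le C_a$. If $t\ge N^{-2}$, the expected number of sites reached at time $t$ by a path from $0$ that leaves $B(0,r\sqrt t)$ is at most $C_{a,\omega}e^{-\omega r}$.*

*Proof.* For $s\le t$, apply Proposition 5(b) to the first moment of $1\wedge(|y|/\sqrt s-r+1)_+$, with $M=N\wedge(C_ae^{\omega r}/s)^\Omega$. At level $M$ we have $e^{bs}\le Ce^{\Omega\omega r}$. Taking $r=0$ bounds $m_N(s)$.

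If $s\ge N^{-2}$, the walk in (2.1) travels distance $(r-1)\sqrt s$ with probability at most $Ce^{-(\Omega+1)\omega r}$. Hence
$$E\,\#\{y\in X_s^0:|y|\ge r\sqrt s\}\le Ce^{-\omega r}.$$

Choose $j_*$ with $2^{-j_*}t\in[N^{-2},2N^{-2})$. A path leaving $B(0,r\sqrt t)$ has displacement at least $cr2^{j/4}\sqrt{2^{-j}t}$ over some dyadic interval of length $2^{-j}t$ with $j\le j_*$. For $j=j_*$ we read "oscillation" for "displacement" and use (2.1) directly. By additivity and the bound on $m_N$ before and after that interval, the expected number of endpoints is at most $C\sum_j2^je^{-c\omega r2^{j/4}}$. Since $\omega$ is arbitrary, the claim follows. ∎

**Lemma 7 (regularity).** *Let $0<t\le t_0$ and $|\theta|t\le a$. Suppose $\|A\|\le\rho_1^{-1}$, $|\theta|\le\rho_1^{-3}$ and $|A|/t\le\rho_1^{-\gamma/4}$. Then*
$$P\big(X^A_t(B(x,\rho))>\rho^{2-\gamma}\text{ for some $x$ and some }\rho\in[N^{-1/4},\rho_1]\big)\le C_a\rho_1.$$
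*For $A=\{0\}$ and $t=t_0$, the bound improves to $C_a\rho_1/N$.*

*Proof.* By summing over dyadic scales, it suffices to bound by $C\rho$ the probability that some ball of radius $2\rho$ has mass above $\rho^{2-\gamma}$. By Lemma 6 the expected mass outside $B(0,\rho^{-4})$ is at most $C\rho^3$, which handles distant balls.

The remaining balls are covered by $C\rho^{-10}$ balls $B(x,3\rho)$. Let $g_x$ be a Lipschitz bump equal to $\rho^{\gamma-2}$ on $B(x,3\rho)$ and supported in $B(x,4\rho)$. Then $g_x\le C\rho^\gamma w_\rho(\cdot-x)$.

At level $M=N\wedge\rho^{-\Omega}$, Lemma 3 applies to $w_\rho(\cdot-x)$ with $B,I\le C\rho^{-\gamma/4}$. So, for a large fixed $p$,
$$E_M(1-e^{-X_t(g_x)})^p\le C_p\rho^{p\gamma/2}\le C\rho^{11}.$$
Expand the power and use Proposition 5(a) to get the same bound at level $N$. A union bound finishes the proof. For $A=\{0\}$, use Proposition 5(b) and keep the factor $X_0(q_t\varphi)\le C/M$ in Lemma 3. ∎

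**Proof of Theorem 2(a),(b).** Let $A_N\to\mu$ regularly and $0<t\le t_0$. For each large $M$, Proposition 5(a) applies to $A_N$ and $\mu^{[M]}$ for all large $N$. So the Laplace functionals of $X_t^{A_N}$ converge, and the limit depends only on $\mu$. It does not depend on the position or orientation of the lattice.

By Lemmas 6 and 7, $\|X_t^{A_N}\|$ is tight. Norm-bounded sequences are weakly precompact, with limits in $\mathcal M$. Thus $X_t^{A_N}$ converges in law. By Skorokhod's representation we may assume, along subsequences, that it converges regularly almost surely.

We can therefore iterate, using the Markov property. This gives all finite-dimensional distributions and the Markov property of the limit. A diagonal argument shows that $\mathbf P^\mu$ is continuous in $\mu$ on each compact set $\{\|\mu\|\le K\}$.

Part (b) is the limit of self-duality for the sets $\mathrm{Ber}(f)$ and $\mathrm{Ber}(g)$. ∎

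For fixed $\theta$, $\|A\|\le K$, $t\le t_0$ and $r\geq1$, Proposition 5(a) with $M=N\wedge Cr^\Omega$ gives
$$EX_t^A(B(0,r))^3\le Cr^C.\tag{4.2}$$

**Proof of Theorem 2(c).** Work at level $M=\delta^{-\Omega'}$, started from $\mu^{[M]}$, where $\Omega'$ is a large absolute constant. Define $U$ with $\varphi_s\equiv g$, and let $H=e^{-X(g)}(1+U)$. The derivations of (3.1) and (3.4) apply, with $\partial_s\varphi_s=0$ and $J\varphi=O(\delta)$.

The terms $Q(g)$ and $\ell_MX(g)$ cancel. So $e^{X(g)}\mathcal LH$ equals the expression in braces in (c), up to an error
$$C_g(\delta^{1/2}+M^{-1/4}\delta^{-C})R^C(1+Q).$$
By (2.8) and (2.9), the identity in (c) holds at level $M$ with error $O(\delta^{1/2}M^{C\gamma})$. We choose $\gamma$ so small that this tends to $0$.

By (4.2), we may cut off $p_\delta$ at distance $1/\delta$. Proposition 5(a) then transfers each term to the limit with error $CM^{-c}\delta^{-C}\to0$. Uniform integrability also follows from (4.2). ∎

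### Clusters

From now on *step $k$* means time $kt_0$, and $X_{(k)}=X_{kt_0}$. Let $\mathcal C(y,k)$ be the set reached at step $k+1$ from the site $y$ at step $k$, and let $\mathcal C=\mathcal C(0,0)$.

A set $G$ is *$\varepsilon$-good at $y$* if $G\subset B(y,1/\varepsilon)$, $|G|\ge\varepsilon$ and $\|G-y\|\le1/\varepsilon$. The cluster $\mathcal C(y,k)$ is *$\varepsilon$-good* if it contains such a set.

**Lemma 8.** *For fixed $\theta$:*

*(i) $P(\mathcal C\ne\emptyset)\le C/N$.*

*(ii) $\beta(\varepsilon):=\limsup_NE[\#\mathcal C;\ \mathcal C\text{ not $\varepsilon$-good}]\to0$ as $\varepsilon\to0$.*

*Proof.* (i) Let $a_t(u)=N\,E[1\wedge u|X^0_t|]$. At level $M$, the dominating branching process survives to time $t$ with probability at most $(b_++1/t)/M$. Proposition 5(b), with $g\equiv u$ and $M=N\wedge u^\Omega$, gives $a_t(u)\le C(\log u+1/t)$ for large $u$.

Thus $a_{2^{-j}}(4^{j+1})\le4^j$ for $j\ge j_0$, where we also require $2^{1-j_0}\le t_0/2$. By additivity, $a_{t+s}(u)\le a_t(a_s(u))$. Iterating gives, for every $j$,
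$$a_{t_0}(4^j)\le\sup_{t_0/2\le t\le t_0}a_t(4^{j_0})\le C.$$
Let $j\to\infty$.

(ii) For small $\varepsilon$, the cluster is good if $|\mathcal C|\ge\varepsilon^{1/3}$ and $\|\mathcal C\|\le\varepsilon^{-1/3}$. By (i), failure of the first condition contributes at most $C\varepsilon^{1/3}$. For the second, $N\,E|\mathcal C|^2\le C$ by Proposition 5(b). Also $\limsup_NN\,P(\|\mathcal C\|>K)\to0$ as $K\to\infty$, by Lemmas 6 and 7. Cauchy–Schwarz gives
$$\lim_{K\to\infty}\limsup_NE[\#\mathcal C;\|\mathcal C\|>K]=0,\tag{4.3}$$
which completes the proof. ∎

We record three consequences.

First, by (i) and self-duality, $X_{(k)}$ has mean density at most $C$ for every $k\ge1$ and every initial set.

Second, if $A_N\to\mu$ regularly, then by (i)
$$\mathbf P^\mu(X_{(k+1)}\ne0)-o(1)\le P(X^{A_N}_{(k+1)}\ne\emptyset)\le\mathbf E^\mu[1\wedge C|X_{(k)}|]+o(1).\tag{4.4}$$
In particular $\pi_\theta(\mu)$ is nondecreasing in $\theta$. Define
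$$\theta_c=\inf\{\theta:\pi_\theta\not\equiv0\}.$$

Third, the masses $|X^{A_N}_{(k)}|$ are uniformly integrable in $N$. For $k=1$ this follows from (4.2) and Lemma 6. For larger $k$ use induction and
$$E\big[|X_{(k+1)}|;\|X_{(k)}\|>K\big]\le CE\big[|X_{(k)}|;\|X_{(k)}\|>K\big].$$

## 5. Positive association and the lower bound

Let $\Lambda$ be a square or the whole plane. Define the *restricted process* by
$$\hat X_0=A_N,\qquad\hat X_{k+1}=\bigcup_{y\in\hat X_k\cap\Lambda}\mathcal C(y,k).$$
Measures in $\mathcal M$ do not charge lines, so restriction to $\Lambda$ preserves regular convergence. Hence $(\hat X_k)$ converges in law when $A_N\to\mu$ regularly.

The next lemma says that stirring contributes no noise in the limit.

**Lemma 9.** *Let $A_N\to\mu$ regularly. Let $F$ be a bounded function of $(\hat X_1,\dots,\hat X_n)$ that is weakly continuous at each point of $\mathcal M^n$. Let $\mathcal S(F)$ be the expected sum of the squared jumps of $E[F|\mathcal F_s]$ at stirring marks. Then $\mathcal S(F)\to0$.*

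*Proof.* First let $F=e^{-X_{t_0}(g)}$, with $g\geq0$ Lipschitz and compactly supported. Take $Y$ and $H$ as in the proof of Proposition 5, with both levels equal to $N$. Let $\bar H_s(X)=E_YH(X,Y_{t_0-s})$.

By (4.1), $\bar H_s(X_s)$ is a martingale plus a continuous drift whose total variation tends to $0$ in $L^1$. Also $\bar H_{t_0}(X_{t_0})-F\to0$ in $L^1$. So the difference between this martingale and $E[F|\mathcal F_s]$ tends to $0$ in $L^1$. By Burkholder's weak-type inequality, its quadratic variation tends to $0$ in probability.

The quadratic variation of $E[F|\mathcal F_s]$ is bounded in $L^2$. It therefore suffices to control the stirring jumps of $\bar H$.

We have $\|q_sX\|_\infty\le N\wedge CR(1+N^{-1/2}/s)$. By (2.4), a swap in $X$ changes $U$ by at most
$$\frac{CR}N\int_0^\delta\|\nabla q_s\|_1\|q_sX\|_\infty\,ds\le R^CN^{-7/4}.$$
It changes $Z$ and $U'$, which are linear in $X$, by at most $R^C\varepsilon^{-C}N^{-2}\le R^CN^{-7/4}$, with $\varepsilon$ as in Section 3. The swap rate is at most $CN^3R$. So the expected sum of squares is $O(N^{-1/2+C\kappa})$, which tends to $0$.

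For general $F$, consider the interval between steps $k-1$ and $k$. By Theorem 2(a) and tightness of the norms, $E[F|\mathcal F_{kt_0}]$ is asymptotically a function of $(\hat X_1,\dots,\hat X_k)$ that is continuous on products of the compact norm balls.

By Stone–Weierstrass it can be approximated in $L^2$, uniformly for large $N$, by polynomials in the variables $e^{-\hat X_i(g)}$. These polynomials can be kept uniformly bounded by composing with a polynomial approximation of a truncation. The first part, applied conditionally on step $k-1$, handles each monomial. Finally, the stirring contribution of each interval is the square of a seminorm dominated by the $L^2$ norm. ∎

Suppose $F_1,F_2$ as in Lemma 9 are both increasing. Their covariance is the expected sum of products of the jumps of the two martingales. At births and deaths these products are nonnegative, so $\liminf\operatorname{Cov}(F_1,F_2)\ge0$. Continuous test functions suffice for association [EPW], and we obtain:

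**(FKG)** *In the limit, the masses that the $\hat X_k$ give to finitely many polygonal regions are positively associated.*

**Proposition 10.** *If $\theta<\theta_c$, the level-$N$ process dies out for all large $N$. Moreover $\theta_c>-\infty$.*

*Proof.* Suppose the process with parameter $\theta$ survives along a sequence of levels. Fix $\alpha>0$. We show that $\pi_{\theta+3\alpha}\not\equiv0$.

*A starting set.* By submultiplicativity, $m_N\ge1$ at all times. Pass to a subsequence along which $m_N(kt_0)$ converges for every $k$. The limits are either bounded or have infinitely many records. In both cases there are arbitrarily large $n$ with
$$m^*:=\sup_{s\le nt_0}m_N(s)\le Cm_N(nt_0)$$
for large $N$, where $C$ does not depend on $n$.

Let $t=(n-1)t_0$ and $\bar m(A)=E|X^A_t|\le m^*|A|$. Then $m_N(nt_0)=N\,E\bar m(\mathcal C)$. By (4.3) and Lemma 8(i), there are sets $A_N$ with $\|A_N\|\le K$ and $\bar m(A_N)\ge2cm^*$, where $K$ and $c$ do not depend on $n$. Along a further subsequence, $A_N\to\mu_n$ regularly.

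By uniform integrability, choose $K'$ such that
$$h_s(A)=E\big[|X^A_{t-s}|\wedge K'\big]/m^*$$
satisfies $h_0(A_N)\ge c$. The function $h$ is space-time harmonic. Adding a particle increases it by an amount in $[0,1/N]$.

*Perturbing the rates.* Let $P'$ be the law with birth rate $\lambda N+\alpha$ and death rate $N-\alpha$. Let $\Sigma$ be the sum of $|\Delta h|$ over possible deaths, plus one quarter of the sum over possible birth arrows. Let $\Gamma$ be the rate-weighted sum of $(\Delta h)^2$ over swaps.

Under $P'$, the drift of $h$ is $\alpha\Sigma$. The rate-weighted sum of its squared birth and death jumps is at most $2\Sigma$. Since $e^{-x}\le1-x+x^2$ for $|x|\leq1$, the drift of $e^{-\alpha h/2}$ is at most $\alpha^2\Gamma/4$.

By Lemma 9, $\int_0^t\Gamma\,ds\to0$ in $P$-probability. By (2.2), the same holds under $P'$. Stopping when this integral reaches a small constant gives
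$$P'(X_t=\emptyset)\le e^{-\alpha c/2}+o(1).$$

*Conclusion.* After rescaling space, $P'$ is the process at level $N^2/(N-\alpha)$ with parameter $\theta+2\alpha+o(1)$, run at speed $(1-\alpha/N)^2$. This also bounds the expected mass in (2.2).

By monotonicity and (4.4), at parameter $\theta+3\alpha$ we get
$$\mathbf E^{\mu_n}[1\wedge C|X_{(k)}|]\ge1-e^{-\alpha c/2}\qquad(k\le n-3).$$
A limit point $\mu$ of $(\mu_n)$ in $\{\|\cdot\|\le K\}$ satisfies this for all $k$. So $\pi_{\theta+3\alpha}(\mu)>0$.

For the last claim, take $M$ large and $\theta=-\ell_M-1/t_0$. By (2.1) and Proposition 5(b), $m_N(t_0)\le e^{-1}+CM^{-c}\le\frac12$ for all $N\ge M$. Then $\pi_\theta\equiv0$ by (4.4). ∎

## 6. Growth and seeds

We use the standard contour bound for oriented percolation [D, §10].

**(P)** *Suppose sites $(i,k)$ with $i+k$ even and $k\geq0$ are declared closed, in such a way that any $m$ sites are all closed with probability at most $p^m$. If $p$ is below an absolute constant, then with probability at least $\frac12$ an infinite oriented path from the origin avoids closed sites.*

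Tile the plane by squares of side $\sqrt h$. A *$u$-brick* is a set of $\lceil uhN\rceil$ sites in one square which gives mass at most $\rho^{2-\gamma}$ to every ball of radius $\rho\in[N^{-1/4},\sqrt h]$. We say that paths *produce* a set if they reach all of its points.

**Lemma 11.** *(i) There is $a_0$ such that, for every large integer $r_0$, there is $u_0$ with the following property. Let $u\ge u_0$, let $h$ be small, and let $\theta=a_0/h$. With probability at least $1-r_0^{-3}$, the paths from a $u$-brick that stay within $r_0\sqrt h$ of its square produce, at time $h$, a $u$-brick in that square and in each of its eight neighbours.*

*(ii) Given $v,K,u$, there are $a,p>0$ such that the following holds for small $h$ and $\theta=a/h$. Let $A$ consist of $\lceil vhN\rceil$ sites in one square, with $\|A\|\le K$. With probability at least $p$, the paths from $A$ that stay within distance $1$ of the square produce a $u$-brick in it at time $h$.*

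*Proof.* Consider $A$ as in (ii), with arbitrary fixed $a$. After a translation this includes the case of a brick. Let $0\le g\le1$ be a $C/\sqrt h$-Lipschitz bump supported in one of the nine squares and equal to $1$ on its central quarter. Work first at level $M=h^{-\Omega}$, where $bh\to a$.

Apply (2.7) to $k(x,y)=\int_0^hq_{2s}(x-y)\,ds\le C\log M$. By (2.4), the last sum in (2.7) is at least $Q/2$. So
$$\mathcal LX^{(2)}(k)\le C\log M\,(|X|^2/h+|X|)-Q/2.$$
Lemma 3 gives $E|X_s|^2=O(h^2)$ for $s\le h$. Hence $E\int_0^hQ_s\,ds=O(h^2\log M)=o(h)$.

By (2.6), $X_h(g)$ equals $m:=e^{bh}X_0(q_hg)$, plus a martingale term, minus a nonnegative term of mean $o(h)$. The martingale term has variance at most $C_avh^2$, and $2c_1e^avh\le m\le C_avh$ with $c_1$ absolute. Since $X_h(g)\ge0$, we get $EX_h(g)^2\le m^2+C_avh^2$. Therefore
$$EX_h(g)\ge c_1e^avh,\qquad\operatorname{Var}X_h(g)\le C_avh^2.$$
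By Proposition 5(a), these bounds also hold at level $N$.

By Lemma 7, $X_h$ violates the ball condition with probability $O(\sqrt h)$. By Lemma 6, confining paths to distance $r\sqrt h$ loses expected mass at most $C_ae^{-r}vh$.

For (i), take $v=u$ and $c_1e^{a_0}\geq3$. By Chebyshev's inequality, the failure probability is at most $C(u^{-1}+e^{-r_0}+\sqrt h)$. For (ii), take $c_1e^av\ge4u$ and $r=h^{-1/2}$, and use the Paley–Zygmund inequality. ∎

**Consequence: $\theta_c<\infty$.** Associate $(i,k)$ with the square of index $(10r_0i,0)$ at time $10r_0kh$. A brick there produces bricks at $(i\pm1,k+1)$ through $20r_0$ applications of (i). Call the site closed if it has a brick and this attempt fails.

Attempts in the same generation with $|i-i'|\ge4$ use disjoint regions. So any $m$ sites are closed with probability at most $(20r_0^{-2})^{m/4}$. Fix $r_0$ large, and apply (P) and (4.4) to a regularly convergent subsequence of bricks.

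**Lemma 12.** *Fix $\theta$, $\varepsilon>0$, $u\ge u_0$, $r\ge1$ and $\zeta>0$. There is $p>0$ such that the following holds for large $N$. From any set that is $\varepsilon$-good at $0$, with probability at least $p$ the paths staying in $B(0,1/\varepsilon+2r+2)$ produce at step $1$ a set $G$ with*
$$G\subset[-r,r]^2,\qquad\|G\|\le C(u,r),\qquad d\big(G,u1_{[-r,r]^2}dx\big)\le\zeta.\tag{6.1}$$
*The constant $C(u,r)$ does not depend on $\varepsilon$ or $\zeta$.*

*Proof.* Take $h$ small, with $t_0/h$ an integer. A union of $u$-bricks, one in each square contained in $[-r,r]^2$, satisfies (6.1).

First use the parameter $a/h$, with $a$ large. Some square carries mass at least $c(\varepsilon)h$ of the good set, so Lemma 11(ii) gives a brick with positive probability.

In each later interval of length $h$, the failure event of a brick is independent of the family of all but $(2r_0+5)^2$ of the others. By the Lovász local lemma, all bricks in squares meeting $B(0,1/\varepsilon+2r)$ succeed together with probability at least $c(h)>0$. After $O(h^{-1/2})<t_0/h$ intervals, all these squares contain bricks, and they keep them while the successes continue.

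The resulting probability is bounded below uniformly in $N$. By (2.2) and Lemma 6, the same is true at parameter $\theta$. ∎

**Lemma 13.** *Fix $\theta$, $\eta>0$ and a compactly supported $\mu\in\mathcal M$. Let $A_N=\mu^{[N]}$. There are $u,r,\zeta$ such that, for large $N$, every $G$ satisfying (6.1) has*
$$E\big|X_{(1)}^{A_N}\setminus X^G_{(1)}\big|\le\eta .$$

*Proof.* Let $f=u1_{[-r,r]^2}$, and first take $G=\mathrm{Ber}(f)$. By time reversal, the expectation is at most
$$\frac1N\sum_{x\in A_N}\sum_yP\big(x\in\mathcal C(y,0),\ \mathcal C(y,0)\cap G=\emptyset\big).$$
An $\varepsilon$-good set inside $[-r,r]^2$ is missed by $G$ with probability at most $e^{-u\varepsilon}$. By Lemmas 6 and 8, the upper limit of the sum is at most
$$|\mu|\big(\beta(\varepsilon)+Ce^{-u\varepsilon}+C_{\varepsilon,\mu}e^{-r}\big).$$
Choose $\varepsilon$, and then $u$ and $r$, to make this at most $\eta/2$.

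By additivity, the expectation in the lemma equals $E|X_{(1)}^{A_N\cup G}|-E|X^G_{(1)}|$. Passing to the limit,
$$\mathbf E^{\mu+f\,dx}|X_{(1)}|-\mathbf E^{f\,dx}|X_{(1)}|\le\eta/2.$$

If no $\zeta$ worked, there would be counterexamples $G_N\to f\,dx$ regularly. Enlarge $A_N\cup G_N$ by adding, in each square of side $N^{-1/4}$, as many points as the two sets share there. The enlarged sets converge regularly to $\mu+f\,dx$. Convergence of the expected masses now gives a contradiction. ∎

## 7. The upper bound

**Proposition 14.** *Suppose $\pi_\theta\not\equiv0$. Then there is $\alpha>0$ such that the level-$N$ process with parameter $\theta-\alpha$ survives for all large $N$, and $\pi_{\theta-\alpha}\not\equiv0$.*

*Proof.* Fix a small $\eta>0$. By Lévy's zero–one law, $\pi_\theta(X_{(k)})\to1$ on survival. So some $\mu\in\mathcal M$ has $\pi_\theta(\mu)>1-\eta$. By Lemma 8(i) and (4.4), we may take $\mu$ compactly supported.

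Let $A_N=\mu^{[N]}$ and take $u,r,\zeta$ from Lemma 13. A *seed at $x$* is a translate by the site $x$ of a set satisfying (6.1). This class is invariant under lattice symmetries.

Let $\hat X$ be the process from $A_N$ restricted to $\Lambda=[-L,L]^2$. Below, $C$ does not depend on $\eta$ or $L$. The notation $o(1)$ refers to $N\to\infty$ followed by $L\to\infty$.

*Step 1: constants and chains.* Apply Lemma 12 with $u=u_0$, $r=1$ and a small fixed tolerance. The set produced is $\varepsilon_0$-good at every site of $B(0,2)$, for an absolute $\varepsilon_0$. Let $p_0$ be the probability that this application gives when the starting set is $(\varepsilon_0/2)$-good. Put
$$\omega_0=1+3\log(1/p_0),\qquad T_*=\lceil e^{\omega_0L}\rceil.$$

A *chain* is a sequence of sites with $y_{i+1}\in\mathcal C(y_i,i)$. It is *long* if $\sum|y_{i+1}-y_i|>L/100$. It is *poor* if more than half of its clusters $\mathcal C(y_i,i)$ are not $\varepsilon$-good. Expected numbers of chains factorize over steps.

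Let $\omega=100(\omega_0+2)$. By Lemma 6, $E\sum_{y\in\mathcal C}e^{\omega|y|}\le C_\omega$ for some $C_\omega\geq e$. Choose $c_2>0$ with $C_\omega^{3c_2}\le e$, and let $n_0=\lfloor c_2L\rfloor$. From a given starting point,
$$E\,\#\{\text{long chains with $n$ steps}\}\le e^{-(\omega_0+1)L}\qquad(n\le3n_0).\tag{7.1}$$
The expected number of poor chains with $n$ steps is at most $2^n(C\beta(\varepsilon)+o(1))^{n/2}$. By Lemma 8(ii) we can fix $\varepsilon\le\varepsilon_0$, independently of $L$, so that
$$E\,\#\{\text{poor chains with $n$ steps}\}\le e^{-(\omega_0+1)L}\qquad(n\ge n_0).\tag{7.2}$$

For $n_0<k\le T_*$, call a point of $\hat X_k$ *improper* if the last $n_0$ steps of some chain of the restricted process leading to it are long or poor. Since $E\hat X_j(\Lambda)\le CL^2$ for $j\ge1$, the total expected mass of improper points is at most
$$CT_*L^2e^{-(\omega_0+1)L}=o(1).\tag{7.3}$$

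*Step 2: choosing the height.* Let $S_k=\sum_{j\le k}\hat X_j(\Lambda^c)$ be the mass that has left through the sides, and let $V_k=\hat X_k(\Lambda)$ be the mass on top.

If $X^{A_N}_{(k+1)}\ne\emptyset$, some particle counted in $S_k+V_k$ has a nonempty cluster. By Lemma 8(i), applied step by step, this happens together with $S_k+V_k<\eta$ with probability at most $C\eta$. So in the limit law $\mathbf P$, (FKG) gives
$$\mathbf P(S_k<\eta/2)\,\mathbf P(V_k<\eta/2)\le\mathbf P(S_k+V_k<\eta)\le C\eta .$$
Let $T$ be the first $k$ with $\mathbf P(S_k<\eta/2)\le\eta^{1/3}$. Then
$$\mathbf P(V_k<\eta/2)\le C\eta^{2/3}\qquad(k<T).\tag{7.4}$$
By (7.1), $ES_{3n_0}=o(1)$. So $T>3n_0$ for large $L$.

We claim that $T\le T_*$. Suppose not. By (7.4) and (7.2), with probability at least $1-C\eta^{2/3}-o(1)$ the restricted process has a chain with $T_*$ steps that is not poor. Then, at $T_*/2$ or more steps, $\hat X$ contains a set that is $\varepsilon$-good at a point of $\Lambda$.

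From such a set, run the following trial. If half its mass is outside $\Lambda$, stop with success. Otherwise its part inside $\Lambda$ is $(\varepsilon/2)$-good. Use Lemma 12 to produce from that part a set that is $\varepsilon_0$-good at a site at least one unit further to the right, and repeat.

A trial lasts at most $3L$ steps. With conditional probability at least $cp_0^{3L}$ it succeeds, adding at least $\varepsilon/2$ to $S$. There is room for $cT_*/L$ trials in disjoint time intervals, and $p_0^{3L}T_*/L\to\infty$. Hence $\mathbf P(S_{T_*}<1)\le C\eta^{2/3}+o(1)<\eta^{1/3}$, a contradiction.

*Step 3: reaching seeds.* Divide $\partial\Lambda$ into $800$ segments of length $L/100$, and divide $\Lambda^c$ into the corresponding radial sectors. By (FKG) and the definition of $T$, some sector receives mass at least $\eta/1600$ by step $T$ with $\mathbf P$-probability at least $1-\eta^{1/2400}$. Let $v$ be the midpoint of its segment.

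Return to level $N$. By (7.3) and $ES_{3n_0}=o(1)$, with the same probability up to $o(1)$ the sector contains a proper point at a step in $(n_0,T]$. Then, at $n_0/2$ or more steps, $\hat X$ contains a set that is $\varepsilon$-good at some $x\in\Lambda$ with $|x-v|_\infty\le L/40$.

At each such step, Lemma 12 produces a seed at $x$ one step later, with conditional probability at least $p$. This $p$ does not depend on $L$. The chance of $n_0/2$ failures is $o(1)$.

In the same way, (7.4) at $k=T-1$ gives a seed at a point of $\Lambda$, at a step in $[T/2,T]$, with probability at least $1-C\eta^{2/3}-o(1)$.

We make two adjustments.

* We may start from any seed $G$ at $0$ instead of $A_N$. By Lemmas 13 and 8(i), with probability at least $1-C\eta$ every point of $X^{A_N}_{(1)}\setminus X^G_{(1)}$ has an empty cluster. All the chains used can then be started from $G$.
* We may confine all paths to $[-2L,2L]^2$ in continuous time. Consider one-step paths that start in $G$ or in some $\hat X_k\cap\Lambda$, $k\le T$, and leave this square. By Lemma 6 with a large exponent, their endpoints have expected mass $o(1)$. So with probability $1-o(1)$ none of them has a nonempty cluster. The final step is confined by Lemma 12.

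We have proved the following. For every $\eta'>0$ there are $L$, $T$ and $v$ with $|v|_\infty=L$ such that, for large $N$ and any seed at $0$, each of the following moves succeeds with probability at least $1-\eta'$, using only paths in $[-2L,2L]^2$:

* a *side move* produces a seed within sup-distance $L/40$ of $v$, at a step in $[1,2T]$;
* a *top move* produces a seed at a point of $\Lambda$, at a step in $[T/2,T]$.

The same holds for the images of $v$ under lattice symmetries. By (2.2) and Pinsker's inequality, the moves succeed with probability at least $1-2\eta'$ at parameter $\theta-\alpha$, for some $\alpha>0$ independent of $N$. We use this parameter from now on.

*Step 4: steering.* Two suitably reflected side moves displace a seed by any chosen one of $\pm2Le_1,\pm2Le_2$, with sup-norm error at most $L/20$. While the seed is at sup-distance more than $2L$ from a target, such a double move reduces its $\ell^1$ distance to the target by at least $1.9L$.

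For $i+k$ even, define the space–step windows
$$\mathcal W_{i,k}=\big(100Li\,e_1+[-10L,10L]^2\big)\times[1000kT,\ 1000kT+2T].$$
To go from a seed in $\mathcal W_{i,k}$ to $\mathcal W_{i\pm1,k+1}$, use double moves until the seed is within $2L$ of the centre of the target. Then make a top move, and repeat. Stop at the first seed in the target window.

If no move fails, this reaches the window within an absolute number of moves. It uses only marks within $200L$ of the centre of the starting window. By the strong Markov property, both targets are reached with probability at least $1-C'\eta'$, where $C'$ is absolute.

Start with a seed in $\mathcal W_{0,0}$. In each later window, launch the two attempts from the earliest seed delivered by its parents. Call $(i,k)$ closed if it receives a seed and one of its attempts fails.

This event is determined by step $1000(k+2)T$. Given the marks up to step $1000kT$, it has probability at most $C'\eta'$. Such events for the same $k$ are conditionally independent when the values of $i$ differ by at least $10$. So any $m$ sites are all closed with probability at most $(C'\eta')^{m/20}$.

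For small $\eta'$, (P) shows that the process survives from a seed with probability at least $\frac12$. By additivity it then survives from a single site with positive probability. Finally, (4.4), applied to a regularly convergent subsequence of seeds, gives $\pi_{\theta-\alpha}\not\equiv0$. ∎

**Proof of Theorems 1 and 2(d).** Proposition 10 and the consequence of Lemma 11 show that $\theta_c$ is finite. By Propositions 10 and 14, for large $N$ the process dies out if $\theta<\theta_c$ and survives if $\theta>\theta_c$. Hence $N(\lambda_c(N)-1)-\ell_N\to\theta_c$, which is Theorem 1. Proposition 14 also shows that $\{\theta:\pi_\theta\not\equiv0\}$ is open, so this set equals $(\theta_c,\infty)$. ∎
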